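\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The Betti numbers of Siegel modular varieties of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
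\maketitle

\begin{abstract}
Let $\A_g$ be the moduli space of principally polarized abelian varieties of
dimension $g$. We prove that, as $g\to\infty$, its middle Betti number is asymptotic to
$2\,|\zeta(-1)\zeta(-3)\cdots\zeta(1-2g)|$, and that all its other Betti numbers
together are smaller by a factor $O(g^{-g})$. We prove the same for the
intersection cohomology of the minimal compactification, and uniformly for local
systems whose highest weight has entries at most $g$. For odd $g$ we also find the
asymptotic behavior of the geometric genus, of the middle Hodge numbers and of
the dimensions of spaces of Siegel cusp forms. The proof combines an estimate
for the mass of the torsion in $\Sp_{2g}(\Z)$, an upper bound for the Betti numbers
of $\GL_k(\Z)$, and Arthur's classification.

\vspace{2mm}
\noindent
{\em 2020 Mathematics Subject Classification.}
Primary 14G35, 11F75; Secondary 14K10, 11F46, 11H06, 55N33.

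\vspace{2mm}
\noindent
{\em Keywords and phrases.}
Siegel modular varieties, intersection cohomology, Euler characteristic,
mass formula, limit multiplicities.
\end{abstract}

\section{Introduction}

This paper determines the size of the cohomology of the Siegel modular
variety $\A_g$ when $g$ is large. Put $d=\dim\A_g=g(g+1)/2$ and
$\chi_g=\zeta(-1)\zeta(-3)\cdots\zeta(1-2g)$, so that
$\log|\chi_g|=g^2\log g+O(g^2)$. We show that
\[
\dim H^d(\A_g)=2|\chi_g|\bigl(1+O(g^{-g})\bigr)
\qquad\text{and}\qquad
\sum_{i\neq d}\dim H^i(\A_g)=O\bigl(g^{-g}|\chi_g|\bigr).
\]
The same formulas hold for the intersection cohomology of the minimal
compactification. Theorem~\ref{thm_main} gives both statements with coefficients.

Our starting point is the treatment of the boundary in~\cite{EMR1,EMR2,GKM,Morel}.
These papers compute the boundary terms of Lefschetz numbers. The terms are
alternating sums, which Ehrenborg, Morel and Readdy interpret as sums over the
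faces of a weighted complex, and only Levi subgroups whose linear factors are
$\GL_1$ and $\GL_2$ survive in them. The underlying aim is to understand the
cohomology groups themselves, and for these no cancellation is available. Every
$\GL_k(\Z)$ with $k\leq g$ occurs at the boundary of $\A_g$, and its cohomology is
unknown. We show that all these groups together contribute very little.

Harder~\cite{Harder} proved that $\chi_g$ is the orbifold Euler characteristic of $\A_g$.
The ordinary Euler characteristic differs from $2\chi_g$ by a sum over torsion
elements. Ta\"{\i}bi~\cite{Taibi17,Taibi25} computed such sums for small $g$ and
described the intersection cohomology in terms of Arthur parameters; see also~\cite{HT}.
Canning, Petersen and Ta\"{\i}bi~\cite{CPT} study the cohomology of the
compactifications in low degree. Brown, Chan, Galatius and Payne~\cite{BCGP}
obtain exponential lower bounds for the compactly supported cohomology in degrees
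near $2g$. For the moduli space of curves, Harer and Zagier~\cite{HZ} found the
asymptotic behavior of the Euler characteristic, and
Theorem~\ref{thm_euler} is the analogue of their result. Concentration of
cohomology in the middle degree is familiar when the group is fixed and the level
grows~\cite{Savin}. Here the level is $1$ and the group grows. We know of no earlier
asymptotic formula for the middle Betti number of $\A_g$.

Several of our tools come from elsewhere. Estimating the mass of lattices with a
given automorphism goes back to Bannai~\cite{Bannai}, who treated definite
quadratic forms. Bounding a space of harmonic forms through a pointwise
inequality is a method of Li~\cite{Li}. Marshall and Shin~\cite{MS} used the
endoscopic classification to bound non-tempered cohomology in the level aspect. The
work here lies in controlling every constant as the rank grows.

Theorems~\ref{thm_main} and~\ref{thm_odd} use Arthur's classification~\cite{Arthur},
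in the form of Theorem~\ref{thm_arthur}. They inherit its dependence on the twisted
weighted fundamental lemma; see~\cite{AGIKMS}. Theorem~\ref{thm_euler}
and the results of Sections~\ref{sec_mass} and~\ref{sec_GL} do not use it.

The paper is arranged as follows. Section~\ref{sec_prelim} collects facts about
weights, lattices and Arthur parameters. Section~\ref{sec_mass} bounds the mass
of the torsion elements of $\Sp_{2g}(\Z)$, and Section~\ref{sec_GL} bounds the
cohomology of $\GL_k(\Z)$. The main result is stated in Section~\ref{sec_main}.
Its proof occupies Section~\ref{sec_euler}, which treats the Euler characteristic,
and Section~\ref{sec_remove}, which passes to the individual degrees by a recursion
on subsets. In Section~\ref{sec_odd} we count cusp forms when $g$ is odd.

\section{Preliminaries}\label{sec_prelim}

The letter $C$ denotes an absolute constant greater than $1$, whose value may
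change from one occurrence to the next. All implied constants are absolute.
Cohomology has complex coefficients. We write $b(\Gamma,V)$ for the total dimension of
$H^*(\Gamma,V)$ and $e(\Gamma,V)$ for its Euler characteristic. Put
$[n]=\{1,\ldots,n\}$ and $\Gamma_h=\Sp_{2h}(\Z)$.

\subsection{Weights and Euler characteristics}

Let $S=\{s_1>\cdots>s_h\}$ be a set of positive integers. Let $V_S$ be the
irreducible representation of $\Sp_{2h}$ with highest weight
$\lambda_i=s_i-(h+1-i)$. Thus $V_{[h]}$ is trivial. We call $S$ {\em even} if
$\sum\lambda_i$ is even, that is, if $-1$ acts trivially on $V_S$. Write $H^*(S)$ for
$H^*(\Gamma_h,V_S)=H^*(\A_h,V_S)$, and $IH^*(S)$ for the intersection cohomology of
the minimal compactification of $\A_h$ with coefficients in $V_S$. Both vanish
if $S$ is not even. Define
\[
M(S)=2\,|\chi_h|\dim V_S,
\qquad
D(S)=\prod_i s_i\prod_{i<j}(s_i^2-s_j^2).
\]
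We have $\dim V_S=D(S)/D([h])$ and $D([h])=\prod_{i\leq h}(2i-1)!$. Hence the functional
equation of $\zeta$ gives
\begin{equation}\label{eq_M}
M(S)=2D(S)\prod_{i=1}^h\frac{2\zeta(2i)}{(2\pi)^{2i}} .
\end{equation}

\begin{lemma}\label{lem_ratio}
Let $S\subseteq[2g]$ have $g$ elements and let $T\subseteq S$ have $k\geq1$ elements. Then
\[
M(T)\leq C^{gk}g^{k^2}
\qquad\text{and}\qquad
M(S-T)\leq C^{gk}g^{k^2-2gk}M(S).
\]
\end{lemma}
\begin{proof}
For $i\leq g$ the $i$th factor of the product in~\eqref{eq_M} lies between
$(2\pi)^{-2g}$ and $1$, so it suffices to estimate $D$. First, $D(T)\leq(2g)^{k^2}$.
Next, for $t\in S$ let $P_t=\prod_{s\in S-\{t\}}|t-s|\,|t+s|$. The $2g-2$ integers
$t\pm s$ are distinct and nonzero, so $P_t\geq((g-1)!)^2\geq C^{-g}g^{2g}$. Therefore
\[
\frac{D(S)}{D(S-T)}
=\frac{\prod_{t\in T}tP_t}{\prod_{t,t'\in T,\ t>t'}(t^2-t'^2)}
\geq C^{-gk}g^{2gk}(2g)^{-k^2}. \qedhere
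\]
\end{proof}

An arithmetic group $\Gamma$ has a rational Euler characteristic $\chi(\Gamma)$, which
is multiplied by $n$ on passing to a subgroup of index $n$. We have
$\chi(\Gamma_h)=\chi_h$ by~\cite{Harder}. For a finite-dimensional representation $V$,
\begin{equation}\label{eq_Brown}
e(\Gamma,V)=\sum_{\gamma}\chi(Z(\gamma))\,\tr(\gamma^{-1}\mid V),
\end{equation}
where $\gamma$ runs over the finitely many conjugacy classes of elements of finite
order and $Z(\gamma)$ is the centralizer in $\Gamma$; see~\cite{Brown,Horozov}.

\subsection{Euclidean lattices}

The {\em slope} of a Euclidean lattice is the logarithm of its covolume divided by
its rank. A lattice is {\em semistable} if no nonzero sublattice has smaller slope.
Every lattice $L$ has a unique {\em canonical filtration}
$0=L_0\subset\cdots\subset L_s=L$ by primitive sublattices such that the quotients
$\gr_i=L_i/L_{i-1}$ are semistable with slopes $\mu_1<\cdots<\mu_s$;
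see~\cite[Section~1]{Grayson}. Put $k_i=\rk\gr_i$, $\mu^-(L)=\mu_1$ and $\mu^+(L)=\mu_s$.
Nonzero sublattices of $L$ have slope at least $\mu^-(L)$, and nonzero torsion-free
quotients have slope at most $\mu^+(L)$. A primitive sublattice $0\neq A\neq L$
belongs to the canonical filtration exactly when $\mu^+(A)<\mu^-(L/A)$.
Below $\|u\|$ denotes the operator norm.

\begin{lemma}\label{lem_lattice}
{\rm(a)} A nonzero homomorphism $u:A\to Q$ of Euclidean lattices satisfies
$\|u\|\geq e^{\mu^-(Q)-\mu^+(A)}$.

{\rm(b)} If $L$ has rank $k$, the number of endomorphisms $u$ of $L$ with
$\|u\|\leq e^2$ is at most
\[
C^{k^2}\prod_{i<j}e^{k_ik_j(\mu_j-\mu_i)}.
\]
\end{lemma}
\begin{proof}
For (a), compare the covolumes of $A/\ker u$ and $u(A)$.

For (b), identify $L\otimes\R$ with the orthogonal sum of the $\gr_i\otimes\R$, and
write $u$ as a matrix of blocks $u_{ij}:\gr_j\otimes\R\to\gr_i\otimes\R$. Each block has
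norm at most $e^2$. We choose the blocks in decreasing order of $i-j$. Suppose that two
endomorphisms have the same blocks before $(i,j)$. Their difference maps $L_j$
into $L_i$ and $L_{j-1}$ into $L_{i-1}$, so its $(i,j)$ block lies in
$\Hom(\gr_j,\gr_i)$. By (a), the possible values of $u_{ij}$ are at mutual distance
at least $e^{\mu_i-\mu_j}$. Packing balls in a normed space of dimension $k_ik_j$ shows
that there are at most $(1+2e^{2+\mu_j-\mu_i})^{k_ik_j}$ of them. Multiply these bounds.
\end{proof}

\subsection{Arthur parameters}

An automorphic representation of $\PGL_n$ over $\Q$ has {\em level one} if it is
unramified at every prime. Its {\em weights} are the $n$ entries $y_1,\ldots,y_n$ of its
infinitesimal character. For $\pi$ cuspidal and $m\geq1$, the symbol $\pi[m]$
has the $nm$ weights $y_a+\frac{m-1}2-j$, where $0\leq j<m$.

Let $\Psi(S)$ be the set of unordered formal sums
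\[
\psi=\pi_0[m_0]\boxplus\cdots\boxplus\pi_\ell[m_\ell]
\]
with the following two properties. Each $\pi_i$ is a self-dual cuspidal representation
of level one of some $\PGL_{n_i}$, orthogonal if $m_i$ is odd and symplectic if $m_i$
is even. The weights of the factors are the elements of $S\cup\{0\}\cup-S$, each
occurring once. We call $\psi$ {\em tempered} if every $m_i$ is $1$.

Recall that $IH^*(S)$ is the relative Lie algebra cohomology of the discrete
spectrum~\cite{BC,Looijenga,SS}. The next statement is the resulting form of Arthur's
multiplicity formula~\cite{Arthur,AMR}; see Ta\"{\i}bi's appendix to~\cite{HT}
and~\cite[Theorem~4.7.2]{Taibi25}.

\begin{theorem}[Arthur, Arancibia--M{\oe}glin--Renard, Ta\"{\i}bi]\label{thm_arthur}
Let $|S|=h$. There is a graded decomposition
$IH^*(S)=\bigoplus_{\psi\in\Psi(S)}H_\psi$ with $\dim H_\psi=2^{h-\ell}$.
If $\psi$ is tempered, then $H_\psi$ lies in degree $h(h+1)/2$. If in addition $\ell=0$,
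then each of the $2^h$ discrete series representations of $\Sp_{2h}(\R)$ with
infinitesimal character $S$ contributes exactly one dimension to $H_\psi$.
\end{theorem}

In particular $|\Psi(S)|\leq\dim IH^*(S)$.

\section{The mass of the torsion elements}\label{sec_mass}

Let $\zeta_m$ be a primitive $m$th root of unity, $\Phi_m$ its minimal polynomial, and
$\varphi(m)$ the degree of $\Phi_m$. An {\em $m$-lattice} is a finitely generated
torsion-free $\Z[\zeta_m]$-module $L$ with a nondegenerate alternating $\Z$-valued form
that is invariant under $\zeta_m$. Its {\em rank} is its rank over $\Z$, and its
{\em determinant} is $[L^\vee:L]$. The {\em mass} of a set of isomorphism classes
is $\sum|\chi(\Aut L)|$.

We use two counting facts. First, $\Z^r$ has at most $j^{2r}$ subgroups of
index $j$, as one sees from the Hermite normal form. Second, suppose that
every member of a set $\mathcal L$ is commensurable with some member of a set
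$\mathcal L'$, in a way that leaves at most $n$ possibilities inside the rational
span of each $L'\in\mathcal L'$. Then the mass of $\mathcal L$ is at most $n$ times the
mass of $\mathcal L'$. Indeed, the mass of the set of pairs $(L,L')$ can be computed from
either side, by the multiplicativity of $\chi$.

\begin{lemma}\label{lem_mass}
The $m$-lattices of rank $r>0$ and determinant $\delta$ have mass at most
\[
\delta^{Cr}|\chi_{r/2}|\quad\text{if } m\leq2,
\qquad\qquad
\delta^{Cr}C^{r^2}r^{r^2/8}\quad\text{if } m\geq3.
\]
\end{lemma}
\begin{proof}
If $m\leq2$, then $L$ has index $\sqrt\delta$ in a unimodular symplectic lattice.
There is one such lattice of rank $r$, and its mass is $|\chi_{r/2}|$. This gives the
first bound.

Let $m\geq3$. Let $E=\Q(\zeta_m)$, let $E^+$ be its real subfield, and put
$f=\varphi(m)/2$ and $n=r/\varphi(m)$. Since $m\leq C^{\varphi(m)}$, we have $m^n\leq C^r$.
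The different of $E/\Q$ has a purely imaginary generator $\theta$. Hence the
alternating form is $\tr_{E/\Q}(\theta^{-1}H)$, where $H$ is an integral Hermitian form
with the same dual lattice.

Choose a lattice $L'\supseteq L$ that is maximal among those on which $H(x,x)$ is
integral. Then $L'\subseteq(\zeta_m-\zeta_m^{-1})^{-1}L^\vee$, so $[L':L]\leq2^r\delta$. Thus
it suffices to bound the mass of the possible lattices $L'$.

Let $\mathcal P$ be the set of primes of $E^+$ dividing $m\delta$. Then
$\prod_{\mathfrak p\in\mathcal P}N\mathfrak p\leq(m\delta)^f$. Outside $\mathcal P$ the
extension is unramified and $L$ is self-dual. So the Hermitian space $L\otimes\Q$ is
determined by its signatures and by one of two local invariants at each
$\mathfrak p\in\mathcal P$. This leaves at most $(n+1)^f(m\delta)^f$ spaces.

The maximal lattices in each space form one genus. If the signatures are
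$(p_v,n-p_v)$ and $\epsilon$ is the quadratic character of $E/E^+$, the mass of this genus is
\[
2\prod_{v\mid\infty}2^{-n}\binom{n}{p_v}
\;\prod_{j=1}^n|L(1-j,\epsilon^j)|
\;\prod_{\mathfrak p\in\mathcal P}\lambda_{\mathfrak p},
\qquad 0<\lambda_{\mathfrak p}\leq(N\mathfrak p)^n .
\]
For definite spaces this is Shimura's mass formula, with the local factors listed
in~\cite{GHY}. In the other signatures the Tamagawa number is still $2$, and the
Gauss--Bonnet formula inserts the Euler characteristics $\binom{n}{p_v}$ of the
compact duals~\cite{Harder,Gross}.

Now $L(1-j,\epsilon^j)$ is a product of $f$ Dirichlet $L$-values $-B_{j,\eta}/j$ with
conductor dividing $m$. The Bernoulli polynomial $B_j$ is bounded by $j!$ on $[0,1]$,
so each of these values has absolute value at most $m^jj!\leq(mn)^j$. As $n\leq r/2$, we get
\[
\prod_{j=1}^n|L(1-j,\epsilon^j)|\leq(mn)^{r(n+1)/4}\leq C^{r^2}r^{r^2/8}.
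\]
All the other factors that we have met are at most $\delta^{Cr}C^{r^2}$.
\end{proof}

\begin{proposition}\label{prop_torsion}
We have
\[
\sum_{\gamma\neq\pm1}|\chi(Z(\gamma))|=O\bigl(g^{-g}|\chi_g|\bigr),
\]
where $\gamma$ runs over the conjugacy classes of elements of finite order of $\Gamma_g$.
\end{proposition}
\begin{proof}
We may assume that $g$ is large. The conjugacy classes are the isomorphism classes of
pairs $(\Lambda,\gamma)$, where $\Lambda$ is a unimodular symplectic lattice of rank $2g$
and $\gamma$ is an automorphism of finite order. Let $\Lambda_m$ be the kernel of
$\Phi_m(\gamma)$ on $\Lambda$. It is an $m$-lattice, say of rank $r_m$ and determinant
$\delta_m$. The sum $\Lambda'=\bigoplus\Lambda_m$ is orthogonal, and its index $I$ in
$\Lambda$ satisfies $I^2=\prod\delta_m$.

Replacing $\gamma$ by $-\gamma$ costs a factor $2$ and lets us assume $r_1\geq r_2$. Put
$r=2g-r_1$ and $r'=r-r_2$. Then $r$ is even and $r\geq2$.

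We first bound $I$. Let $\Lambda_{<m}$ and $\Lambda_{\leq m}$ be the intersections of
$\Lambda$ with the rational spans of the $\Lambda_l$ for $l<m$ and for $l\leq m$.
Then $I$ is the product of the orders of the groups
$\Lambda_{\leq m}/(\Lambda_{<m}\oplus\Lambda_m)$. Such a group is a quotient of the
projective $\Z[\zeta_m]$-module $\Lambda_{\leq m}/\Lambda_{<m}$, which has rank
$r_m/\varphi(m)$ over $\Z[\zeta_m]$, and it is killed by $\prod_{l<m}\Phi_l(\zeta_m)$.
For $l<m$, the absolute norm of $\Phi_l(\zeta_m)$ is $p^{\varphi(l)}$ if $m/l$ is a
power of a prime $p$, and $1$ otherwise~\cite{Apostol}. For $p\mid m$, the sum of the
$\varphi(m/p^j)$ over $j\geq1$ with $p^j\mid m$ is $\varphi(m)/(p-1)$. Hence
\[
\log I\leq\sum_{m\geq2}r_m\sum_{p\mid m}\frac{\log p}{p-1}\leq Cr\log\log g .
\]
The last step uses the standard bound $O(\log\log 3m)$ for the inner sum, and the
fact that $m\leq Cg^2$ when $r_m\neq0$.

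Now fix $r$. There are at most $C^{r^2}$ characteristic polynomials, since the
coefficients of the factor of degree $r$ are bounded by $2^r$. By the bound on
$I$, there are at most $(\log g)^{Cgr}$ families $(\delta_m)$, and the same bound holds for
$\prod\delta_m^{Cr_m}$. It also holds for the number of possible $\Lambda$ once
$\Lambda'$ is given, since $\Lambda$ has index $I$ in $\Lambda'^\vee$. By
Lemma~\ref{lem_mass}, the classes with this value of $r$ and with given $r_2$
contribute at most
\[
(\log g)^{Cgr}\,|\chi_{r_1/2}|\,|\chi_{r_2/2}|\,g^{r'^2/8}.
\]
Apply Lemma~\ref{lem_ratio} to $S=[g]$, taking for $T$ its last $r/2$ elements and
then its first $r_2/2$ elements. The bound becomes $(\log g)^{Cgr}g^{-N}|\chi_g|$, where
\[
N=g^2-\frac14\Bigl(r_1^2+r_2^2+\frac{r'^2}{2}\Bigr).
\]
If $r\leq g$, then $N\geq gr-r^2/2$. If $r>g$, then $r_1$, $r_2$ and $r'/2$ are all at
most $g$, so the bracket is at most $g(r_1+r_2+r')=2g^2$ and $N\geq g^2/2$. In all
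cases $N\geq gr/4$. Thus $r=2$ and $r=4$ contribute at most $g^{-2g+o(g)}|\chi_g|$. For
large $g$ the remaining values contribute at most
$\sum_{r\geq6}g^{-gr/5}|\chi_g|=O(g^{-6g/5}|\chi_g|)$.
\end{proof}

\section{The cohomology of $\GL_k(\Z)$}\label{sec_GL}

Fix $g$ and let $1\leq k\leq g$. Call a sequence $y=(y_1>\cdots>y_k)$ {\em admissible} if
its differences are integers and $y_1-y_k\leq4g$. Up to translation, $y$ is the
infinitesimal character of an irreducible algebraic representation $W_y$ of $\SL_k$.
The Weyl dimension formula gives
\begin{equation}\label{eq_dimW}
\dim W_y\leq\prod_{j=1}^{k-1}\frac{(4g)^j}{j!}\leq e^{4gk}.
\end{equation}
Let $n(y)$ be the number of cuspidal representations of $\PGL_k$ of level one whose
weights are a translate of $y$.

\begin{proposition}\label{prop_cusp}
If $y$ is admissible, then $n(y)\leq C^{gk}k^{3k^2/4}$.
\end{proposition}
\begin{proof}
We may assume $k\geq2$. Let $G=\SL_k(\R)$, $K=\SO(k)$, $\Gamma=\SL_k(\Z)$ and $X=G/K$.
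Give $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the inner product $\tr(YZ^t)$. This
defines a metric on $X$. We regard the points of $\Gamma\backslash G$ as lattices of
covolume $1$ in $\R^k$.

Let $\pi$ be counted by $n(y)$. Its real component is unitary and has the infinitesimal
character of $W_y$. Hence it has nonzero $(\mathfrak g,K)$-cohomology with coefficients in
$W_y^*$; see~\cite{SR,VZ}. So $\pi$ provides a nonzero $K$-equivariant cusp form
\[
\omega:\Gamma\backslash G\longrightarrow U=\textstyle\bigwedge^*\mathfrak p^*\otimes W_y^* .
\]
Forms coming from different $\pi$ are orthogonal. Their span $\mathcal H$ therefore has
dimension $n(y)$. By~\eqref{eq_dimW} we have $\dim U\leq C^{gk}$.

The Casimir element of $G$ acts on $\mathcal H$ by a scalar of size $O(kg^2)$. The
weights of $K$ on $U$ have coordinates $O(g)$, so the Casimir element of $K$ has norm
$O(kg^2)$ on $U$. Consequently there is $\kappa=Ckg^2$ such that every
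$\omega\in\mathcal H$ satisfies
\begin{equation}\label{eq_energy}
\Delta|\omega|^2\geq-2\kappa|\omega|^2\ \text{ on } X,
\qquad
\sum_Z\|Z\omega\|_2^2\leq\kappa\|\omega\|_2^2 .
\end{equation}
Here $\Delta=\operatorname{div}\operatorname{grad}$, the element $Z$ runs over an
orthonormal basis of $\mathfrak g$, and $\|\cdot\|_2$ is the $L^2$-norm on $\Gamma\backslash X$.

\smallskip
{\em Step 1: little mass lies far out in the cusp.}
Define $\tau$ by $e^{2\tau}=2k\kappa$, so that $\tau=O(\log g)$. For $0<j<k$, let
$\mathcal U_j$ be the set of lattices $L$ having a primitive sublattice $A$ of rank $j$ with
$\mu^-(L/A)-\mu^+(A)>\tau$. Such an $A$ belongs to the canonical filtration, so it is unique.

Shearing $L$ along $A$ changes neither $A$ nor $Q=L/A$. Thus $\mathcal U_j$ is fibered
by the tori $\Hom(Q,A)\otimes\R/\Hom(Q,A)$, which are closed orbits of unipotent radicals. A
cusp form has mean zero on each of them. The characters of such a torus form the lattice
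$\Hom(A,Q)$, whose nonzero elements have norm greater than $e^\tau$ by
Lemma~\ref{lem_lattice}(a). Fourier expansion and~\eqref{eq_energy} now give
\[
\int_{\mathcal U_j}|\omega|^2\leq e^{-2\tau}\sum_Z\|Z\omega\|_2^2\leq\frac{\|\omega\|_2^2}{2k}.
\]
Let $\Omega\subseteq\Gamma\backslash X$ be the set of lattices whose consecutive canonical
slopes differ by at most $\tau$. It is the complement of the $\mathcal U_j$. Hence an
orthonormal basis $(\omega_i)$ of $\mathcal H$ satisfies
\begin{equation}\label{eq_half}
n(y)\leq2\int_\Omega\sum_i|\omega_i(x)|^2\,dx .
\end{equation}

{\em Step 2: a pointwise bound.}
Let $n=\dim X$. By~\eqref{eq_energy}, the function
$u(x,t)=|\omega(x)|^2e^{t\sqrt{2\kappa}}$ is subharmonic on $X\times\R$. This manifold is
simply connected and has nonpositive curvature, so the distance $\rho$ from a point
satisfies $\Delta\rho\geq n/\rho$. It follows that $\rho^{-n}$ times the integral of $u$
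over the sphere of radius $\rho$ is nondecreasing in $\rho$. Therefore
\[
|\omega(x)|^2\leq\frac{2e^{\sqrt{2\kappa}}}{\beta}\int_{B(x,1)}|\omega|^2,
\]
where $\beta$ is the volume of the unit ball in $\R^{n+1}$. We have
$\beta^{-1}\leq C^{k^2}k^{k^2/2}$ and $\sqrt{2\kappa}\leq Cgk$.

Let $\nu(x)$ be the number of $\gamma\in\Gamma$ that move $x$ by a distance at most $2$. The last
integral is at most $\nu(x)\|\omega\|_2^2$. For a unit vector $v\in U$, the sum
$\sum_i|\langle\omega_i(x),v\rangle|^2$ is the maximum of $|\langle\omega(x),v\rangle|^2$
over $\|\omega\|_2=1$. Summing over an orthonormal basis of $U$, we obtain
\begin{equation}\label{eq_point}
\sum_i|\omega_i(x)|^2\leq C^{gk}k^{k^2/2}\,\nu(x).
\end{equation}

{\em Step 3: integration.}
Let $v_k$ be the volume of $\Gamma\backslash X$. Minkowski's formula for the volume of
$\Gamma\backslash G$, divided by the volume of $\SO(k)$, gives
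\[
v_k\leq C^{k^2}\prod_{j=2}^k\zeta(j)\,\Gamma(j/2)\leq C^{k^2}k^{k^2/4},
\]
where $\Gamma(j/2)$ is the gamma function.

Split $\Omega$ according to the ranks $(k_1,\ldots,k_s)$ of the canonical filtration. There
are $2^{k-1}$ parts. On each part use horospherical coordinates: the shapes of the $\gr_i$,
the slopes $\mu_i$, and the extension data. The shapes range over a set of volume at most
$\prod v_{k_i}\leq C^{k^2}k^{k^2/4}$. The slopes satisfy $|\mu_i|\leq k\tau$, so they range over
a set of volume at most $(2k^{3/2}\tau)^k\leq C^{gk}$. The extension data form a nilmanifold,
whose volume is at most the covolume of $\bigoplus_{i<j}\Hom(\gr_j,\gr_i)$. This covolume is
\[
\prod_{i<j}e^{-k_ik_j(\mu_j-\mu_i)} .
\]
An element counted by $\nu(x)$ is an endomorphism of the lattice $x$ of norm at most $e^2$.
By Lemma~\ref{lem_lattice}(b), the product of $\nu(x)$ and this covolume is at most
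$C^{k^2}$. Hence $\int_\Omega\nu\leq C^{gk}k^{k^2/4}$. Combine this
with~\eqref{eq_half} and~\eqref{eq_point}.
\end{proof}

\begin{proposition}\label{prop_GL}
If $W$ is an irreducible algebraic representation of $\GL_k$ with admissible
infinitesimal character, then $b(\GL_k(\Z),W)\leq C^{gk}k^{3k^2/4}$.
\end{proposition}
\begin{proof}
Let $H_!$ be the image of compactly supported cohomology in $H^*(\GL_k(\Z),W)$. It embeds in
the corresponding group for $\SL_k(\Z)$, which is a subquotient of the
$(\mathfrak g,K)$-cohomology of the discrete spectrum~\cite{Borel}. By~\cite{MW}, the discrete
representations of level one occur with multiplicity one and have the form $\pi[m]$, where
$m\mid k$ and $\pi$ is cuspidal of level one on $\PGL_{k/m}$. If $\pi[m]$ contributes, then the
weights of $\pi$ are admissible and are determined by $W$ and $m$. By~\cite{VZ}, each
representation contributes at most $2^{1+\dim\mathfrak p}$ dimensions. So
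Proposition~\ref{prop_cusp} gives $\dim H_!\leq C_1^{gk}k^{3k^2/4}$ for an absolute constant $C_1$.

We show by induction on $k$ that $b(\GL_k(\Z),W)\leq\beta_k$, where
$\beta_k=C_1^{gk}(16k)^{3k^2/4}$. The case $k=1$ is clear. For $k\geq2$, the long exact sequence of
the Borel--Serre boundary, its covering by closed faces, and van Est's theorem give
\[
b(\GL_k(\Z),W)\leq\dim H_!+\sum_Pb\Bigl(\prod_i\GL_{k_i}(\Z),H^*(\mathfrak n_P,W)\Bigr).
\]
Here $P$ runs over the proper standard parabolic subgroups, with Levi subgroup $\prod\GL_{k_i}$.

By Kostant's theorem, the irreducible constituents of all the $H^*(\mathfrak n_P,W)$ are indexed
by the ordered partitions of the entries of the infinitesimal character into at least two
blocks. Up to translation, the blocks are the infinitesimal characters on the factors, so these
are admissible. There are at most $k^k$ ordered partitions. Since $k^2-\sum k_i^2\geq2(k-1)$,
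the sum over $P$ is at most
\[
k^k(16k)^{-3(k-1)/2}\beta_k\leq\beta_k/2 .
\]
Also $\dim H_!\leq\beta_k/2$, which completes the induction.
\end{proof}

Taking $g=k$ and $W$ trivial, we obtain the following.

\begin{corollary}
The sum of the Betti numbers of $\GL_k(\Z)$ is at most $C^{k^2}k^{3k^2/4}$.
\end{corollary}

What matters below is that $3/4<1$. The Levi subgroup $\GL_g$ of $\Sp_{2g}$ has to be
compared with $|\chi_g|=g^{g^2+o(g^2)}$.

\section{The main result}\label{sec_main}

Let $S$ have $g$ elements. The condition $S\subseteq[2g]$ says that the highest weight
$\lambda$ of $V_S$ satisfies $\lambda_1\leq g$. Recall that $d=g(g+1)/2$ and
$M(S)=2|\chi_g|\dim V_S$.

\begin{theorem}\label{thm_main}
Uniformly over the even sets $S\subseteq[2g]$ with $g$ elements, we have
\[
\dim H^d(S)=M(S)\bigl(1+O(g^{-g})\bigr),
\qquad
\sum_{i\neq d}\dim H^i(S)=O\bigl(g^{-g}M(S)\bigr).
\]
Both formulas also hold with $IH^*(S)$ in place of $H^*(S)$.
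\end{theorem}

The formulas in the introduction are the case $S=[g]$. We finish the proof in
Section~\ref{sec_remove}.

\section{The Euler characteristic}\label{sec_euler}

The next theorem needs no bound on the highest weight.

\begin{theorem}\label{thm_euler}
Uniformly over all even sets $S$ with $g$ elements,
\[
e(\Gamma_g,V_S)=2\chi_g\dim V_S\,\bigl(1+O(g^{-g})\bigr).
\]
Moreover $|e(\Gamma_h,V_S)|\leq C\,M(S)$ for every $h\geq0$ and every $S$ with $h$ elements.
\end{theorem}
\begin{proof}
In~\eqref{eq_Brown}, the classes $\pm1$ contribute $2\chi_g\dim V_S$ if $S$ is even, and $0$
otherwise. The trace of an element of finite order has absolute value at most $\dim V_S$.
Both claims now follow from Proposition~\ref{prop_torsion}.
\end{proof}

The sign of $\chi_g$ is $(-1)^d$. So this theorem alone shows that the cohomology of $\A_g$ in
degrees of the same parity as $d$ has dimension at least $(2-o(1))|\chi_g|$. These degrees
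are odd when $g\equiv1,2\pmod 4$.

\section{Removing entries of $S$}\label{sec_remove}

Fix $g$. In this section $S$ is a subset of $[2g]$ with $h\leq g$ elements. Define
\[
B(S)=\max\bigl(\dim H^*(S),\dim IH^*(S)\bigr),
\qquad
F(k)=C_0^{gk}g^{3k^2/4},
\]
and
\[
R(S)=\sum_{\emptyset\neq T\subseteq S}F(|T|)\,B(S-T).
\]
Here $B(\emptyset)=1$, and $C_0$ is an absolute constant large enough for the next two lemmas.
Note that $F(k)F(l)\leq F(k+l)$.

\begin{lemma}\label{lem_boundary}
We have $\sum_i|\dim H^i(S)-\dim IH^i(S)|\leq R(S)$.
\end{lemma}
\begin{proof}
By~\cite{GHM}, $IH^*(S)$ is the hypercohomology of a middle weighted complex on the reductive
Borel--Serre compactification. This complex maps to the direct image of $V_S$, whose
hypercohomology is $H^*(S)$. The cone of the map is supported on the boundary. On the stratum of a
parabolic subgroup $P$, its cohomology sheaves come from a direct summand of
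$H^*(\mathfrak n_P,V_S)$. (These facts pass from a neat normal subgroup to $\Gamma_h$ by taking
invariants.) So the left-hand side is at most the sum, over the boundary strata, of the
total dimension of the compactly supported cohomology with coefficients in
$H^*(\mathfrak n_P,V_S)$.

There is one stratum for each proper standard parabolic subgroup. It is the locally symmetric
space of a group $\GL_{k_1}(\Z)\times\cdots\times\GL_{k_s}(\Z)\times\Gamma_{h-k}$, where
$k=\sum k_i\geq1$. By Kostant's theorem, a stratum together with an irreducible constituent of
$H^*(\mathfrak n_P,V_S)$ is given by a subset $T\subseteq S$ of size $k$, a sign for each element of
$T$, and an ordered partition of $T$ into blocks of sizes $k_i$. For a given $T$ there are at most
$(2k)^k$ choices. The constituent is the tensor product of $V_{S-T}$ with representations of the
$\GL_{k_i}$. Up to translation, their infinitesimal characters are the signed blocks, so they
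are admissible.

Poincar\'e duality replaces compact supports by ordinary cohomology. It dualizes the coefficients
and may twist them by determinants, which preserves admissibility. By
Proposition~\ref{prop_GL} and the K\"unneth formula, each constituent contributes at most
$C^{gk}g^{3k^2/4}B(S-T)$. Finally $(2k)^k\leq C^{gk}$.
\end{proof}

\begin{lemma}\label{lem_nontempered}
The sum of $\dim H_\psi$ over the non-tempered $\psi\in\Psi(S)$ is at most $R(S)$.
\end{lemma}
\begin{proof}
Write $\psi=\psi'\boxplus\psi''$, where $\psi''$ consists of the factors with $m_i\geq2$. Let $T$ be
the set of positive weights of $\psi''$. Its size $k$ is at least $1$. If $0$ is a weight of $\psi'$,
then $\psi'\in\Psi(S-T)$. Otherwise $\psi'\boxplus1\in\Psi(S-T)$, where $1$ is the trivial
representation of $\PGL_1$. So for given $\psi''$ there are at most $|\Psi(S-T)|\leq B(S-T)$ choices
of $\psi'$, by Theorem~\ref{thm_arthur}.

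It remains to count the $\psi''$ with a given $T$. We choose the weights of its factors, which
are among the $2k+1$ elements of $T\cup\{0\}\cup-T$, and the integers $m_i$. There are at most
$(2k+1)^{Ck}\leq C^{gk}$ choices. They determine the weights of each $\pi_i$, and these are
admissible. Since $\sum n_im_i\leq2k+1$ and $m_i\geq2$, we have $\sum n_i\leq k$. By
Proposition~\ref{prop_cusp}, there are at most $C^{gk}g^{3k^2/4}$ choices for the $\pi_i$. To
conclude, use $\dim H_\psi\leq2^g$.
\end{proof}

\begin{proposition}\label{prop_recursion}
We have
\[
B(S)\leq C\,M(S)+4R(S)
\qquad\text{and}\qquad
R(S)\leq\sum_{\emptyset\neq T\subseteq S}C^{g|T|}g^{3|T|^2/4}M(S-T).
\]
\end{proposition}
\begin{proof}
The tempered part of $IH^*(S)$ lies in a single degree. By Lemma~\ref{lem_nontempered},
$\dim IH^*(S)$ therefore exceeds the absolute value of the Euler characteristic of $IH^*(S)$ by at
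most $2R(S)$. Using Lemma~\ref{lem_boundary} twice, we get
$B(S)\leq|e(\Gamma_h,V_S)|+4R(S)$. Theorem~\ref{thm_euler} gives the first inequality.

Substitute the first inequality repeatedly in the definition of $R(S)$. An ordered partition
$(T_1,\ldots,T_j)$ of a nonempty set $T\subseteq S$ gives the term
$4^{j-1}F(|T_1|)\cdots F(|T_j|)\,C\,M(S-T)$. If $|T|=k$, there are at most $k^k$ ordered partitions,
and the product of the $F(|T_i|)$ is at most $F(k)$. The second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Now let $|S|=g$. There are at most $2^g$ subsets $T$. By Proposition~\ref{prop_recursion} and
Lemma~\ref{lem_ratio},
\[
\frac{R(S)}{M(S)}\leq\sum_{k=1}^gC^{gk}g^{7k^2/4-2gk}.
\]
The terms with $k\leq8$ are at most $C^gg^{-2g}$. For every $k$ the exponent of $g$ is at most
$-gk/4$, so for large $g$ the terms with $k\geq9$ are at most $g^{-gk/5}$. Hence
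\begin{equation}\label{eq_R}
R(S)=O\bigl(g^{-g}M(S)\bigr).
\end{equation}
By Theorem~\ref{thm_arthur} and Lemma~\ref{lem_nontempered}, the part of $IH^*(S)$ outside degree
$d$ has dimension at most $R(S)$. By Lemma~\ref{lem_boundary}, the part of $H^*(S)$ outside degree
$d$ has dimension at most $2R(S)$. Theorem~\ref{thm_euler} then gives $\dim H^d(S)$, and
Lemma~\ref{lem_boundary} gives $\dim IH^d(S)$.
\end{proof}

\section{Cusp forms and Hodge numbers for odd $g$}\label{sec_odd}

When $g$ is odd we can also say how the middle cohomology is distributed among the discrete
series. Let $q_g(p)$ be the number of subsets of $[g]$ with sum $p$.

\begin{theorem}\label{thm_odd}
Let $g\to\infty$ through odd values. The following hold uniformly over the even sets
$S\subseteq[2g]$ with $g$ elements, where $\lambda$ is the highest weight of $V_S$.
\begin{itemize}
\item[(1)] The number of self-dual cuspidal representations of $\PGL_{2g+1}$ of level one with
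weights $S\cup\{0\}\cup-S$ is asymptotic to $2^{-g}M(S)$.
\item[(2)] The space of Siegel cusp forms for $\Gamma_g$ of weight
$(\lambda_1+g+1,\ldots,\lambda_g+g+1)$ has dimension asymptotic to $2^{-g}M(S)$. In particular the
geometric genus of $\A_g$ is asymptotic to $2^{1-g}|\chi_g|$.
\item[(3)] Uniformly for $0\leq p\leq d$, the Hodge number $h^{p,d-p}$ of the $L^2$-cohomology of
$\A_g$ is asymptotic to $2^{1-g}|\chi_g|\,q_g(p)$.
\end{itemize}
\end{theorem}
\begin{proof}
We first bound the number of tempered $\psi\in\Psi(S)$ with $\ell\geq1$. Only one factor has $0$ as a
weight. Choose another factor $\pi$, with weights $T\cup-T$. The Langlands parameter of $\pi_\infty$ is
a sum of $|T|$ two-dimensional representations, each with determinant the sign character. The
central character of $\pi$ is trivial, so $|T|$ is even. As $g$ is odd, $T\neq S$.

The parameter $\psi$ is determined by $\pi\boxplus1\in\Psi(T)$ and by the sum of its other factors,
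which lies in $\Psi(S-T)$. By the symmetry between $T$ and $S-T$, the number of such $\psi$ is at most
\[
2\sum_{1\leq|T|\leq g/2}B(T)\,B(S-T).
\]
Put $k=|T|$. Proposition~\ref{prop_recursion} and Lemma~\ref{lem_ratio} give
$B(T)\leq C^{gk}g^{k^2}$ and
\[
B(S-T)\leq M(S)\sum_{j=0}^{g-k}C^{g(k+j)}g^{3j^2/4+(k+j)^2-2g(k+j)} .
\]
Put $l=k+j$. Since $k\leq\min(l,g/2)$, the total exponent of $g$ in a term of $B(T)B(S-T)/M(S)$ is
\[
k^2+\frac34j^2+l^2-2gl\leq\frac74l^2+\frac18gl-2gl\leq-\frac18gl .
\]
For $l\leq15$ this exponent is at most $-2g+O(1)$. For $l\geq16$ and large $g$ the term is at most
$g^{-gl/9}$. There are at most $C^g$ terms, and $\dim H_\psi\leq2^g$. So these parameters contribute
$O(g^{-g}M(S))$ to $\dim IH^*(S)$. By Lemma~\ref{lem_nontempered} and~\eqref{eq_R}, so do the
non-tempered parameters.

The remaining parameters are the representations in (1), and each contributes $2^g$ dimensions.
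Thus Theorem~\ref{thm_main} implies (1). Since $g^{-g}=o(2^{-g})$, Theorem~\ref{thm_arthur} now shows
that each discrete series representation with infinitesimal character $S$ has multiplicity
$(1+o(1))2^{-g}M(S)$ in the discrete spectrum of $\Gamma_g$.

For the holomorphic discrete series this multiplicity is the dimension in (2). The geometric
genus is the dimension of the space of cusp forms of weight $g+1$; see~\cite{Freitag}.
For $S=[g]$, exactly $q_g(p)$ of the $2^g$ discrete series have cohomology of type $(p,d-p)$. Since
$q_g(p)\geq1$, this gives (3).
\end{proof}

\begin{remark}
{\rm
For even $g$ the same proof disposes of all the parameters with $\ell\geq1$ except those of the form
$\pi\boxplus1$, with $\pi$ on $\PGL_{2g}$. We have not shown that these are negligible, so
Theorem~\ref{thm_odd} is proved only for odd $g$. They lie in the middle degree and do not affect
Theorem~\ref{thm_main}.
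}
\end{remark}

\end{document}
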